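# Arithmetic Betti bounds for singular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y\subset\mathbb P^n$ be a hypersurface of degree $d\ge4$ and logarithmic height $h$ over $\mathbb Z$, with arbitrary singularities. Let $B_p$ be the dimension of the étale cohomology created or destroyed by reduction modulo $p$. We prove that $\prod p^{B_p}$ divides the first nonvanishing Taylor term of the discriminant at the equation of $Y$. Hence $\sum B_p\log p\le (n+1)(d-1)^n(h+(n+1)\log 2d)$. The same holds over all number fields, and in that generality the coefficient of $h$ is optimal. We also treat hypersurfaces in a singular variety and arbitrary systems of equations.

## 1. Introduction

**1.1.** Let $K$ be a number field, and let $Y$ be a separated scheme of finite type over $\mathcal O_K$. For a prime $\mathfrak p$ of residue characteristic $p$ and a prime number $\ell\ne p$, there are specialization maps between the cohomology groups of the geometric fibres,
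$$\mathrm{sp}^i\colon \mathrm H^i_c(Y_{\bar{\mathfrak p}};\mathbb F_\ell)\to \mathrm H^i_c(Y_{\bar K};\mathbb F_\ell).$$
The subject of this paper is the *arithmetic Betti number*
$$\widehat B(Y)=\sum_{\mathfrak p}B_{\mathfrak p}(Y)\,\lambda(\mathfrak p),$$
where

- $B_{\mathfrak p}(Y)=\sup_{\ell\ne p}\sum_i(\dim\ker \mathrm{sp}^i+\dim\operatorname{coker}\mathrm{sp}^i)$, and
- $\lambda(\mathfrak p)=\log\#(\mathcal O_K/\mathfrak p)/[K:\mathbb Q]$, which is $\log p$ when $K=\mathbb Q$.

It measures how far all the reductions of $Y$, taken together, depart from the topology of $Y(\mathbb C)$. We bound it by the degree and height of the equations. The *height* $h$ of a finite family of polynomials over $\mathcal O_K$ is the average of $\log H_\sigma$ over the embeddings $\sigma\colon K\to\mathbb C$. Here $H_\sigma$ is the maximum of $1$ and the absolute values of the images of the coefficients.

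**1.2.** Over an algebraically closed field of any characteristic, Betti numbers were bounded by Katz [Kat] and Wan–Zhang [WZ]. Pan, Zhang and Zhang [PZZ] obtained the bound $3\deg(X)d^n+O(d^{n-1})$ for degree $d$ hypersurfaces in any $n$-dimensional projective variety $X$. Such results control one term $B_{\mathfrak p}(Y)$ at a time. The theorems of Deligne [Del], Katz–Laumon [KL] and Orgogozo [Org] show that almost all terms vanish, but give no estimate.

Estimates in terms of height are available for coarser invariants. Absolute irreducibility was treated by Ostrowski, Noether and Ruppert [Rup]. For a zero-dimensional system in $n$ variables, D'Andrea, Ostafe, Shparlinski and Sombra [DOSS] bound the primes at which the number of solutions changes; the coefficient of $h$ in their bound has order $d^{3n+1}$. Elliott and Schost [ES] treat equidimensional components.

**1.3. The discriminant of a singular hypersurface.** Let $\operatorname{disc}$ be the discriminant of forms of degree $d$ in $n+1\ge2$ variables. It is a primitive integral polynomial of degree
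$$D=(n+1)(d-1)^n.$$
For a form $f$ over $\mathcal O_K$ and a form $g$ with indeterminate coefficients, write
$$\operatorname{disc}(f+tg)=t^m\operatorname{disc}_f(g)+O(t^{m+1}),\qquad \operatorname{disc}_f\ne0 .$$
Let $\mathfrak D(f)$ be the ideal generated by the coefficients of $\operatorname{disc}_f$. It is never zero, and it equals $(\operatorname{disc}f)$ when the generic fibre is smooth. The first result extends Dedekind's inequality between ramification and discriminant to every dimension and to arbitrary singularities in both fibres.

**Theorem 1** ($\Leftarrow$ Theorem 5.2). *Let $Y\subset\mathbb P^n_{\mathcal O_K}$ be defined by a form $f$ of degree $d\ge4$. Then*
$$\prod_{\mathfrak p}\mathfrak p^{B_{\mathfrak p}(Y)}\quad\text{divides}\quad\mathfrak D(f).$$
*If $\mathfrak p\nmid\mathfrak D(f)$, then $Y$ is locally acyclic over $\mathcal O_K$ at $\mathfrak p$ for all $\ell\ne p$. The converse holds when $p>D+1$.*

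**Theorem 2** ($\Leftarrow$ Theorem 5.2). *Under the same hypotheses,*
$$\widehat B(Y)\le (n+1)(d-1)^n\bigl(h(f)+(n+1)\log 2d\bigr).$$

**Remark 1.4.**

1. As $K$ varies, the coefficient of $h(f)$ cannot be lowered. For fixed $n$, the order $d^n\log d$ of the other term is also optimal. See Example 5.3.
2. A single $B_{\mathfrak p}(Y)$ can have order $d^n$. Bounding the set of bad primes and multiplying by a geometric Betti bound would therefore lose a factor $d^n$. Theorem 1 avoids this loss.

The leading term persists in an ambient variety with arbitrary singularities.

**Theorem 3** ($\Leftarrow$ Theorem 6.1). *Let $X\subset\mathbb P^N_{\mathcal O_K}$ be a closed subscheme whose generic fibre has dimension $n\ge1$. There are constants $C$ and $C_d$, depending on $X$ and on $(X,d)$ respectively, such that every form $f$ of degree $d$ satisfies*
$$\widehat B(X\cap\{f=0\})\le\bigl((n+1)\deg(X_K)\,d^n+Cd^{n-1}\bigr)h(f)+C_d.$$

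For arbitrary systems we obtain an arithmetic counterpart of the Milnor–Thom bound.

**Theorem 4** ($\Leftarrow$ Theorem 6.4). *Let $Y\subset\mathbb A^n_{\mathcal O_K}$ be defined by any number of polynomials of degree at most $d$, where $d\ge2$, and of joint height $h$. Then*
$$\widehat B(Y)\le C(n)\,d^n(h+\log d),$$
*with $C(n)$ effectively computable. The same bound holds for the changes in the Betti numbers of ordinary cohomology.*

**1.5. Uniformity in $p$ and $\ell$.** The proofs bound the sheaves of vanishing cycles themselves. They therefore also give an explicit form of Deligne's generic base change theorem.

**Theorem 5** ($\Leftarrow$ Theorem 7.1). *Let $Y$ be as in Theorem 4, and let $\pi\colon Y\to\mathbb A^m$ be a coordinate projection. There is a nonzero $c\in\mathcal O_K$ of height at most $C(n)d^n(h+\log d)$ with the following property. For every $\ell$, the complexes $R\pi_!\mathbb F_\ell$ and $R\pi_*\mathbb F_\ell$ are universally locally acyclic over $S=\operatorname{Spec}\mathcal O_K[1/\ell c]$, and their formation commutes with every base change $S'\to S$.*

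We do not prove that Betti numbers are independent of $\ell$ at the exceptional primes. There we only bound their distance from the complex Betti numbers.

**1.6. Organization.** Section 2 compares the available methods. Section 3 collects facts about nearby cycles and Euler characteristics. Section 4 proves the Arithmetic Degeneration Lemma, on which everything else rests. Section 5 applies it in projective space, Section 6 to general varieties, and Section 7 to base change.

## 2. How to control reduction modulo $p$?

**Method 2.1** (Elimination [Rup, DOSS, ES]). One expresses a property by the nonvanishing of a determinant or resultant, and estimates its size. This gives explicit results for points and components. The $\ell$-adic cohomology in characteristic $p$ has no comparable description by matrices over the ground field.

**Method 2.2** (Spreading out [Del, KL, Org]). One simplifies the generic fibre by fibrations, resolutions or alterations, and discards the primes at which the construction degenerates. This applies to all cohomology groups. It does not measure what happens at a discarded prime.

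**Method 2.3** (Conductor formulas). When the generic fibre is smooth, the valuation of the discriminant is related to the singularities of the special fibre; see Eriksson [Eri] and Poonen–Stoll [PS]. The local model is the Deligne–Milnor formula, proved by Beraldo and Pippi [BP]. For a singular generic fibre the discriminant is zero. Over $\mathbb C$, its order of vanishing was computed by Aluffi and Cukierman [AC]. The device of keeping the lowest term of a perturbed resultant goes back at least to Canny [Can].

**2.4. The approach taken here.** We place $f$ in a generic pencil $f+tg$ and study its cohomology over the $p$-adic discs $v(t)\ge a$. There are three steps.

First, the vanishing cycles of $Y$ form a perverse sheaf, and one Euler characteristic dominates all its Betti numbers. This combines Katz's Euler characteristic trick with the hypersurface formula of [PZZ].

Second, the dimension of the cohomology over the disc, integrated with respect to $a$, is at most $v(\mathfrak D(f))$. The wild correction comes from the theory of Huber [Hub01] and Ramero [Ram], and it has the favourable sign.

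Third, that dimension is at least the Euler characteristic of the first step for *every* $a$ between $0$ and $1$. This is where the multiplicities come from. The proof uses tilting [Sch] to compute the cohomology of a tube whose radius is as small as a uniformizer. For another use of local tilting in the study of nearby cycles, see Hansen–Zavyalov [HZ].

## 3. Preliminaries

### 3.1. Notation and conventions

**3.1.1.** In local statements, $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_p$, and $\bar{\mathcal O}$ is its integral closure in an algebraic closure. The valuation $v$ takes the value $1$ on a uniformizer $\varpi$ of $\mathcal O$. The valuation of a polynomial is the least valuation of a coefficient. Subscripts $s$ and $\eta$ denote the geometric special and generic fibres.

We put $\Lambda=\mathbb F_\ell$ with $\ell\ne p$. Functors are derived and Tate twists are omitted. For a locally closed subscheme $Z$, we write $\Lambda_Z$ for its constant sheaf extended by zero. The total dimension of $\mathrm H^*(V;\mathcal F)$ is $B(V,\mathcal F)$.

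**3.1.2.** Over an algebraically closed field, $u_!$ and $u_*$ induce the same map on Grothendieck groups of constructible complexes [Lau]. The case of $\Lambda$-coefficients follows from the $\ell$-adic case by Brauer lifting, since reduction modulo $\ell$ commutes with both functors [UYZ, §5.2]. In particular, Euler characteristics with and without compact support agree.

### 3.2. Nearby cycles

**3.2.1.** Let $X$ be separated of finite type over $\mathcal O$ or $\bar{\mathcal O}$. Let $\Psi\colon D^b_c(X_\eta,\Lambda)\to D^b_c(X_s,\Lambda)$ be the nearby cycle functor. For a complex $\mathcal F$ on $X$, put
$$\Phi(\mathcal F)=\operatorname{Cone}(\mathcal F_s\to\Psi\mathcal F_\eta).$$
We use the following facts.

1. $\Psi$ is perverse t-exact. It commutes with duality, proper direct image, smooth pullback, and extension of the algebraically closed valued ground field [Ill94, §4], [HS].
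2. Give a scheme over a trait the perverse t-structure for which closed points of the special and generic fibres have dimensions $0$ and $1$. If $\mathcal F[1]$ is perverse, then so is $\Phi(\mathcal F)$ [Ill94, 4.6]. For an affine open immersion $j$, the functors $j_!$ and $j_*$ are t-exact, by Gabber's affine Lefschetz theorem [Ill03, §2].
3. $R\Gamma(X_s,\Psi\mathcal F)$ is the cohomology of $\mathcal F$ on the geometric rigid generic fibre of the formal completion of $X$ [Hub96, 3.5.13].
4. $\mathcal F$ is universally locally acyclic (ULA) if and only if $\Phi(\mathcal F)=0$. Over any base, the relative dual $\mathbb D\mathcal F$ of a ULA complex is ULA and commutes with base change, and $\mathbb D\mathbb D\mathcal F=\mathcal F$ [LZ], [HS].

**Lemma 3.2.2.** *Let $j\colon U\to X$ be an affine open immersion over $\mathcal O$, and let $\mathcal P$ be perverse on $U_\eta$. Then $j_!\Psi\mathcal P\to\Psi j_!\mathcal P$ is injective and $\Psi j_*\mathcal P\to j_*\Psi\mathcal P$ is surjective. The cokernel of the first map and the kernel of the second have the same class in the Grothendieck group.*

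*Proof.* Pass to the strict henselization of a finite extension of $\mathcal O$. Since $\Lambda$ is finite, we may assume that $\mathcal P$ descends to the generic fibre and that the inertia group $I$ acts trivially on $\Psi\mathcal P$.

Let $\mathcal F$ be the direct image of $\mathcal P$ on $U$. Then $\mathcal F[1]$ is perverse and $\mathcal F_s=R\Gamma(I,\Psi\mathcal P)$, so ${}^{\mathrm p}\mathcal H^0(\mathcal F_s)=\Psi\mathcal P$. By 3.2.1(2), the cone of $j_!\mathcal F_s\to\Psi j_!\mathcal P$ is perverse. Taking ${}^{\mathrm p}\mathcal H^0$ gives the injectivity. The surjectivity is the dual statement. The last assertion follows from 3.1.2 on both fibres. ∎

### 3.3. An Euler characteristic that bounds Betti numbers

**Definition 3.3.1.** For a complex $\mathcal P$ on $\mathbb P^N$ over an algebraically closed field, put
$$\|\mathcal P\|_d=\chi(\mathbb P^N\setminus H_g,\mathcal P),$$
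where $H_g$ is the zero locus of a general form $g$ of degree $d$. This number is additive in distinguished triangles and invariant under duality.

**Lemma 3.3.2.** *Let $\mathcal P$ be perverse and $d\ge4$. Then:*

1. $B(\mathbb P^N,\mathcal P)\le\|\mathcal P\|_d$;
2. $\dim \mathrm H^j(\mathbb P^N;\mathcal P)\le\frac32(d-1)^{-j}\|\mathcal P\|_d$ *for* $j\ge0$;
3. $\|\mathcal P\|_d>0$ *if* $\mathcal P\ne0$.

*Proof.* Choose a general flag $\mathbb P^N=L_0\supset L_1\supset\cdots$ and put $A_i=L_i\setminus L_{i+1}$. The restriction of $\mathcal P[-i]$ to $A_i$ is perverse. Let $b_i^j$ be the dimension of its $\mathrm H^j_c$, and let $\chi_i$ be its Euler characteristic.

Artin vanishing gives $b_i^j=0$ for $j<0$. The perverse weak Lefschetz theorem [PZZ, Lemma 3.2.8] gives $b_i^1\le b_{i+1}^0$, and $b_i^{j+1}=b_{i+1}^j$ for $j\ge1$. As in [Kat] and [PZZ, Lemma 7.5], it follows that
$$e_i:=\chi_i+\chi_{i+1}=b_i^0+b_{i+1}^0-b_i^1\ge b_i^0,\qquad b_i^j\le e_{i+j}.$$
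Excision along the flag yields
$$B(\mathbb P^N,\mathcal P)\le\sum_i(i+1)e_i,\qquad \dim \mathrm H^j(\mathbb P^N;\mathcal P)\le\sum_{i\ge j}e_i\quad(j\ge0).$$

Let $x$ be the hyperplane class and let $\mathrm{cc}$ be Saito's characteristic class, whose degree is the Euler characteristic [Sai]. Restricting to a general hypersurface of degree $d$ and pushing forward multiplies $\mathrm{cc}$ by $-dx/(1-dx)$ [PZZ, Lemma 3.3.6]. Thus
$$\chi_i=\int\frac{x^i}{(1-x)^{i+1}}\,\mathrm{cc}(\mathcal P),\qquad 
\|\mathcal P\|_d=\int\frac{\mathrm{cc}(\mathcal P)}{1-dx}=\sum_i(d-1)^i\chi_i=\sum_ic_ie_i,$$
where $c_0=1$ and $c_i=(d-1)^i-c_{i-1}$. By induction, $\frac23(d-1)^i\le c_i\le(d-1)^i$. In particular $c_i\ge i+1$. This proves (1) and (2). For (3), note that $b_i^0>0$ when $i=\dim\operatorname{Supp}\mathcal P$. ∎

### 3.4. Sheaves on discs

Let $\mathsf C$ be a complete algebraically closed valued extension of $\mathbb Q_p$ with value group $\mathbb Q$. Write $\Omega_a$ for the closed disc $v(t)\ge a$, and $\xi_a$ for its Gauss point. The next lemma is essentially due to Huber [Hub01] and Ramero [Ram]; compare [Bah] and [CTT]. We include a proof because the sign matters.

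**Lemma 3.4.1.** *Let $\Sigma\subset\mathsf C$ be a finite set containing $0$. Let $\mathcal L$ be a lisse sheaf of rank $r$ on $\mathbb A^1\setminus\Sigma$, extended by zero. There is a continuous piecewise affine function $\delta\ge0$ such that, for all but finitely many $a\in\mathbb Q$,*
$$\chi(\Omega_a,\mathcal L)=r\bigl(1-\#(\Sigma\cap\Omega_a)\bigr)+\delta'(a).$$
*If wild inertia at $\xi_a$ acts trivially on $\mathcal L$, then $\delta(a)=0$.*

*Proof.* Let $V$ be the monodromy representation, $G\subset\mathrm{GL}(V)$ its image, and $Z\to\mathbb P^1$ the corresponding Galois cover. Choose a $G$-stable skeleton $\Gamma$ of the Berkovich curve of $Z$, marked by the points above $\Sigma\cup\{\infty\}$, with no edge reversed by $G$. It contains all points above the $\xi_a$.

For $\sigma\ne1$ and a nonclassical point $y$ fixed by $\sigma$, put
$$i_\sigma(y)=\inf_{u\in\mathsf C(Z)^\times}v_y(\sigma u/u-1).$$
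Put $i_\sigma(y)=0$ if $\sigma y\ne y$. For $\tau\ge0$, the set $G_{y,\tau}=\{1\}\cup\{\sigma:i_\sigma(y)>\tau\}$ is a subgroup of wild inertia, hence a $p$-group.

Along a fixed edge, the infimum is computed by a coordinate $x$ on the annulus. At a fixed vertex it is computed by any lift $x$ of a separating element of the residue field, because the completed field of $y$ is unramified over the completion of $\mathsf C(x)$. So $i_\sigma$ is continuous on $\Gamma$. The classical fixed points of $\sigma$ are all marked, and they are simple. Hence $i_\sigma$ is affine on each edge and constant on each ray to a marked point.

Let $y$ be a fixed vertex with smooth projective residue curve $R_y$. For a fixed point $b\in R_y$, let $\partial_bi_\sigma$ be the slope in the direction $b$. We claim that
$$\operatorname{Tr}\bigl(\sigma\mid R\Gamma(R_y,\mathbb Q_\ell)\bigr)=\sum_{\sigma b=b}(1+\partial_bi_\sigma).\tag{3.1}$$
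Choose $\gamma\in\mathsf C$ with $v(\gamma)=i_\sigma(y)$, and let $x$ lift a local parameter at $b$. Then $1+\partial_bi_\sigma$ is the order at $b$ of the reduction of $(\sigma x-x)/\gamma$. If $\sigma$ acts nontrivially on $R_y$, this is the multiplicity of the fixed point, and (3.1) is the Lefschetz formula. Otherwise it is the order of the rational vector field obtained by reducing $(\sigma-1)/\gamma$, and both sides equal $2-2g(R_y)$. This proves the claim. If $b$ is not a direction of $\Gamma$, its summand counts the fixed points in the corresponding open disc, and so it vanishes.

Suppose that no vertex lies above $\xi_a$. Let $L_a(\sigma)$ be the trace of $\sigma$ on the $\mathbb Q_\ell$-cohomology of the preimage of $\Omega_a$, relative to the marked points. Add the points above $\xi_a$ as vertices, and compute $L_a(\sigma)$ by nearby cycles on the resulting semistable model. Nodes and marked points contribute zero. By (3.1), each fixed vertex contributes the sum of its slopes along $\Gamma$. Interior edges cancel, leaving the outward slopes at the points above $\xi_a$.

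Choose a continuous lift $y(a)$ of the path $a\mapsto\xi_a$. An edge through $y(a)$ maps to this path with dilation factor equal to the order of its stabilizer. Therefore
$$L_a(\sigma)=-\frac{d}{da}\sum_{\kappa\in G}i_{\kappa^{-1}\sigma\kappa}(y(a)).$$

Lift the class of $V$ to a virtual character $\beta$ in characteristic zero. Euler characteristics are preserved by reduction modulo $\ell$, so
$$\chi(\Omega_a,\mathcal L)-r\bigl(1-\#(\Sigma\cap\Omega_a)\bigr)=\frac1{|G|}\sum_{\sigma\ne1}L_a(\sigma)(\beta(\sigma)-r)=\delta'(a),$$
where
$$\delta(a)=\sum_{\sigma\ne1}i_\sigma(y(a))(r-\beta(\sigma))=\int_0^\infty|G_{y(a),\tau}|\operatorname{codim}V^{G_{y(a),\tau}}\,d\tau .$$
The integral gives the remaining assertions. ∎

## 4. The arithmetic degeneration lemma

**4.1. Setup.** Let $X\subset\mathbb P^N_{\mathcal O}$ be closed and smooth of pure relative dimension $n\ge1$. Let $W$ be the affine space of forms of degree $d\ge4$. Let $\Delta\in\mathcal O[W]$ be a nonzero polynomial that vanishes at every form whose restriction to $X_\eta$ has a singular zero.

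Fix $f\in W(\mathcal O)$, put $Y=X\cap\{f=0\}$, and write
$$\Delta(f+tg)=t^m\Delta_f(g)+O(t^{m+1}),\qquad\Delta_f\ne0 .$$
By 3.2.1(2), the complex
$$\Phi_f=\Phi(\Lambda_{X\setminus Y}[n])=\Phi(\Lambda_Y)[n-1]$$
is perverse. We regard it as a sheaf on $\mathbb P^N_s$.

**Lemma 4.2** (Arithmetic Degeneration Lemma). *We have $\|\Phi_f\|_d\le v(\Delta_f)$.*

Both sides will be compared with the cohomology of a pencil over a disc. We begin with tubes. Let $\mathrm{pr}\colon M\to X$ be the total space of $\mathcal O_X(d)$.

**Lemma 4.3.** *Let $\rho\in\bar{\mathcal O}$ have valuation $a$ with $0<a<1$. Put $T=\{(x,u)\in M:f(x)+\rho u=0\}$. Then*
$$\mathrm{pr}_*\Psi\Lambda_T\simeq\Lambda_{Y_s}.$$

*Proof.* The assertion is local, and we may make unramified extensions of $\mathcal O$. Fix an affine chart, étale over $\mathbb G_m^n$, on which $f$ is a function. Let $U$ be affine and étale over this chart. By 3.2.1(3),
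$$\mathrm H^i(U_s;\mathrm{pr}_*\Psi\Lambda_T)=\mathrm H^i(U(a);\Lambda),$$
where $U(a)$ is the locus $v(f)\ge a$ in the rigid generic fibre of $U$ over $\mathbb C_p$.

Let $\mathbb F_q$ be the residue field of $\mathcal O$. Let $U^\flat$ be the rigid generic fibre of $U_{\mathbb F_q}\otimes\mathcal O_{\mathbb C_p^\flat}$, and define $U^\flat(a)$ using the reduction $\bar f$. Adjoining all $p$-power roots of the torus coordinates to the rigid generic fibre of $U$ gives a perfectoid space $U_\infty$. Its tilt is the perfection of $U^\flat$, since the two integral models lift the same étale algebra over the perfectoid torus modulo $\varpi$ [Sch, §5]. Moreover $\bar f^\sharp\equiv f\pmod\varpi$. Since $a<1$, tilting identifies the preimages of $U(a)$ and $U^\flat(a)$.

Tilting and perfection preserve étale cohomology, and the cohomology of the limit of a tower is the colimit of the cohomology of its stages [Sch, §7]. The tower over $U(a)$ consists of finite étale maps of $p$-power degree. Hence we get injections
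$$\mathrm H^i(U(a);\Lambda)\hookrightarrow \mathrm H^i(U^\flat(a);\Lambda),$$
natural in $U$.

For all sufficiently large $a'$, restriction from $U^\flat(a')$ to the locus $\bar f=0$ is an isomorphism on cohomology. This is Huber's tubular neighbourhood theorem, in the form valid in every characteristic proved in [Ito, §4]. The $q$-power Frobenius of $U_{\mathbb F_q}$ gives a finite radicial surjection $U^\flat(a')\to U^\flat(qa')$. So the same statement holds for every rational $a'>0$.

The locus $\bar f=0$ comes from a constant family, so its cohomology is $\mathrm H^*(U_s\times_{X_s}Y_s;\Lambda)$. After sheafification, the injections show that $\mathrm{pr}_*\Psi\Lambda_T$ is a subsheaf of $\Lambda_{Y_s}$ placed in degree $0$. It contains the section $1$, so it is all of $\Lambda_{Y_s}$. ∎

**4.4. The generic pencil.** Let $\mathcal O_1$ be the strict henselization of $W_{\bar{\mathcal O}}$ at the generic point of $W_s$. It is a valuation ring with value group $\mathbb Q$ and separably closed residue field. The absolute Galois group $P$ of its fraction field is therefore a pro-$p$ group. Let $\mathsf C$ be a completed algebraic closure of that field, with residue field $k'$. Let $g\in W(\mathcal O_{\mathsf C})$ be the tautological form.

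Consider the family $Y_t=X_{\mathsf C}\cap\{f+tg=0\}$ for $t\in\mathbb G_m$. Let $\mathcal K$ be the direct image of its constant sheaf, extended by zero to $\mathbb A^1$. Let $\Sigma^*$ be the set of $t\ne0$ for which $Y_t$ is singular. Put
$$V_a=\mathrm H^n(\Omega_a;\mathcal K),\qquad\nu(a)=\#(\Sigma^*\cap\Omega_a).$$
Let $\delta$ be the function attached by Lemma 3.4.1 to the restriction of $\mathcal H^{n-1}(\mathcal K)$ to $\mathbb G_m\setminus\Sigma^*$.

**Lemma 4.5.** *The complex $R\Gamma(\Omega_a,\mathcal K)$ is concentrated in degree $n$. We have $\delta(0)=0$, and $\dim V_a=\nu(a)-\delta'(a)$ for all but finitely many rational $a$.*

*Proof.* Forms of degree $d$ separate $2$-jets at one point and $1$-jets at two points. So the forms having two singular zeros on $X_\eta$, or one degenerate singular zero, lie in a subvariety $W'\subset W_\eta$ of codimension at least two. The union of the sets $t^{-1}(W'-f)$ is not dense, so it misses the generic form $g$. Thus for $t\in\Sigma^*$, the only singularity of $Y_t$ is one ordinary double point.

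By weak Lefschetz, duality and the Picard–Lefschetz sequence, the following hold on $\mathbb G_m$:

- $\mathcal H^i(\mathcal K)$ is constant for $i\ne n-1,n$;
- $\mathcal H^n(\mathcal K)$ is constant modulo a punctual subsheaf;
- $\mathcal H^{n-1}(\mathcal K)$ has no punctual sections.

A constant sheaf extended by zero across $0$ has no cohomology on $\Omega_a$. A section of $\mathcal H^{n-1}(\mathcal K)$ on $\Omega_a$ vanishes near $0$, hence everywhere. Finally, constructible sheaves have no cohomology on $\Omega_a$ above degree $1$, by 3.2.1 and Artin vanishing. This proves the concentration.

For $t\in\Sigma^*$, the Euler characteristic of $Y_t$ minus that of a smooth member is $(-1)^n$. Lemma 3.4.1 then gives
$$\chi(\Omega_a,\mathcal K)=(-1)^n\nu(a)+(-1)^{n-1}\delta'(a).$$
The reduction of $g$ is generic. By Bertini's theorem, the family is therefore smooth over the generic point of the special fibre of $\mathbb A^1_{\mathcal O_{\mathsf C}}$. Hence $\mathcal K$ is unramified at $\xi_0$, and $\delta(0)=0$. ∎

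**Lemma 4.6.** *For rational $a$ with $0<a<1$, we have $\dim V_a^P=\|\Phi_f\|_d$.*

*Proof.* Choose $\rho\in\bar{\mathcal O}$ of valuation $a$. On $(M\times\mathbb A^1)_\eta$, let $\mathcal F$ be the constant sheaf of the locally closed set
$$\{(x,w,z):f(x)+\rho zw=0,\ z\ne0\}.$$
Let $\gamma\colon X\times\mathbb A^1\to M\times\mathbb A^1$ be the map $(x,z)\mapsto(x,g(x),z)$, defined over $\mathcal O_1$. Substitute $t=\rho z$. Proper base change and 3.2.1(3) give
$$R\Gamma(\Omega_a,\mathcal K)=R\Gamma\bigl((X\times\mathbb A^1)_{k'},\Psi\gamma^*\mathcal F\bigr).$$

Nearby cycles need not commute with $\gamma^*$, but they do after taking $P$-invariants, by an argument of Deligne [Del, §3]. The evaluation map $X\times W\to M$ is smooth. So $\gamma^*\Psi\mathcal F$ is the special fibre of the direct image of $\gamma^*\mathcal F$ from the fibre over $\operatorname{Frac}\mathcal O_1$. That special fibre is $R\Gamma(P,\Psi\gamma^*\mathcal F)$. Since $P$ is pro-$p$, taking invariants is exact. By Lemma 4.5,
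$$(-1)^n\dim V_a^P=\chi\bigl((X\times\mathbb A^1)_{k'},\gamma^*\Psi\mathcal F\bigr).\tag{4.1}$$
We split $X_{k'}$ into $H=X_{k'}\cap\{\bar g=0\}$ and its complement $X^\circ$.

*The part over $X^\circ$.* Where $w\ne0$, the map $\mu(x,w,z)=(x,zw)$ to $M$ is smooth, and $\mathcal F=\mu^*\Lambda_{T\setminus Y}$. Here $Y\subset T$ lies in the zero section. The map $\mu\gamma$ identifies $X^\circ\times\mathbb A^1$ with $M|_{X^\circ}$. By Lemma 4.3, this part contributes
$$\chi(X^\circ,\Lambda_{Y_s})-\chi(X^\circ,\Psi\Lambda_Y)=(-1)^n\chi(X^\circ,\Phi_f)=(-1)^n\|\Phi_f\|_d.$$

*The part over $H$.* This contributes $\chi(H\times\{w=0\}\times\mathbb A^1,\Psi\mathcal F)$. Let the group of $\ell^b$-th roots of unity act by $(w,z)\mapsto(\zeta w,\zeta^{-1}z)$, and let $\theta$ be the quotient map. The action is free on the set defining $\mathcal F$. The regular representation of an $\ell$-group over $\mathbb F_\ell$ is unipotent, so $\theta_*\mathcal F$ has a filtration with $\ell^b$ isomorphic graded pieces.

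The class of $\theta_*\Psi\mathcal F=\Psi\theta_*\mathcal F$ is therefore divisible by $\ell^b$. The subvariety $H\times\{w=0\}\times\mathbb A^1$ is stable under the action, so its contribution is divisible by $\ell^b$. As $b$ is arbitrary, the contribution is zero. The lemma now follows from (4.1). ∎

*Proof of Lemma 4.2.* By Lemmas 4.5 and 4.6, we have $\|\Phi_f\|_d\le\nu(a)-\delta'(a)$ for almost all rational $a\in(0,1)$. The right side is a step function. Integrate, and use $\delta(0)=0\le\delta(1)$:
$$\|\Phi_f\|_d\le\int_0^1\nu(a)\,da\le\sum_{t\in\Sigma^*}\max(v(t),0).$$
The elements of $\Sigma^*$ are roots of $Q(t)=t^{-m}\Delta(f+tg)\in\mathcal O_{\mathsf C}[t]$. Since $\bar g$ is generic, $v(Q(0))=v(\Delta_f)$. Gauss's lemma gives
$$\sum_{Q(t)=0}\max(v(t),0)=v(\Delta_f)-v(Q),\tag{4.2}$$
where roots are counted with multiplicity. As $v(Q)\ge0$, the lemma follows. ∎

## 5. Reduction of projective hypersurfaces

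**5.1. Setup.** In this section $f$ is a nonzero form of degree $d\ge4$ over $\mathcal O_K$, and $Y\subset\mathbb P^n$ is its zero locus. We apply Section 4 at each prime, with $X=\mathbb P^n$ and $\Delta=\operatorname{disc}$.

Up to sign, the resultant of the partial derivatives of a form $F$ is $\operatorname{disc}F$ times a nonnegative power of $d$ [GKZ, Ch. 13]. Sombra [Som, Lemma 1.3] proved that $|\operatorname{Res}(F_0,\dots,F_n)|\le\prod\|F_i\|_1^{(d-1)^n}$ for complex forms $F_i$ of degree $d-1$. Here $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. Thus
$$|\operatorname{disc}F|\le(d\,\|F\|_1)^D.\tag{5.1}$$

**Theorem 5.2.**

1. *For every $\mathfrak p$, we have $B_{\mathfrak p}(Y)\le v_{\mathfrak p}(\mathfrak D(f))$.*
2. *If $\mathfrak p\nmid\mathfrak D(f)$, then $\Phi(\Lambda_Y)=0$ at $\mathfrak p$ for every $\ell\ne p$. The converse holds if $p>D+1$.*
3. *We have $\widehat B(Y)\le D\,(h(f)+(n+1)\log2d)$.*

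*Proof.* The cone of the specialization map is a shift of $R\Gamma(\mathbb P^n_s,\Phi_f)$. Lemmas 3.3.2 and 4.2 therefore give (1) and the first half of (2).

For the converse, choose $\ell$ to be a primitive root modulo $p$. Then $\mathrm{GL}_r(\mathbb F_\ell)$ has order prime to $p$ for all $r\le D$. The middle Betti number of a smooth hypersurface of degree $d$ is at most $(d-1)^n+1\le D$. So $\delta=0$, and $\dim V_a=\nu(a)\le D$ for almost all $a$. Hence $P$ acts trivially on these $V_a$.

If $\Phi_f=0$, Lemma 4.6 now shows that $\nu(a)=0$ for all $a>0$. Every root of $Q$ lies in $\Sigma^*$, and $Q(1)=\operatorname{disc}(f+g)$ is a unit. By (4.2), $v(\operatorname{disc}_f)=0$.

For (3), let $c$ be a nonzero coefficient of $\operatorname{disc}_f$. It is also a coefficient of $\operatorname{disc}(f+g)$, viewed as a polynomial in $g$. A form of degree $d$ has at most $(2d)^n$ coefficients. Cauchy's inequality on the unit torus and (5.1) give
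$$|\sigma c|\le\bigl((2d)^{n+1}H_\sigma\bigr)^D$$
for every embedding $\sigma$. By (1) and the product formula, $\widehat B(Y)\le\sum v_{\mathfrak p}(c)\lambda(\mathfrak p)\le h(c)$. This proves (3). ∎

**Example 5.3** (Sharpness). Choose an integral Lefschetz pencil $f_0+tf_1$ such that $R(t)=\operatorname{disc}(f_0+tf_1)$ is separable of degree $D$. Let $c$ be its leading coefficient. For a large prime $p$, choose $\theta$ with $R(\theta)=p$. Put $K=\mathbb Q(\theta)$ and $f=cf_0+c\theta f_1$. Then $h(f)=D^{-1}\log p+O(1)$.

The prime $p$ is unramified in $K$, because $R$ is separable modulo $p$. The generic fibre of $Y$ is smooth, and each fibre above $p$ has exactly one ordinary double point. Comparing Euler characteristics gives $B_{\mathfrak p}(Y)\ge1$ for all $\mathfrak p\mid p$. Hence
$$\widehat B(Y)\ge\log p=D\,h(f)-O(1).$$

For the other term, take $d=p$ and $f=\sum x_i^p$. The height is zero, and the fibre at $p$ is a thickened hyperplane. So $\widehat B(Y)\ge(1+o(1))\,d^n\log d$ as $d\to\infty$.

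**Remark 5.4.** The bound improves above the middle degree. For $j\ge0$, the kernel of $\mathrm{sp}^{n+j}$ is a quotient of $\mathrm H^j(\mathbb P^n_s;\Phi_f)$. By Lemma 3.3.2(2), the weighted sum of the dimensions of these kernels is at most
$$\tfrac32(n+1)(d-1)^{n-j}\bigl(h(f)+(n+1)\log2d\bigr).$$
The case $j=n-2$ detects new irreducible components, and gives an exponent quadratic in $d$, as in [Rup].

**Corollary 5.5.** *If $f\not\equiv0\pmod{\mathfrak p}$, then*
$$\sum_i\bigl|\dim \mathrm{IH}^i(Y_s;\Lambda)-\dim \mathrm{IH}^i(Y_\eta;\Lambda)\bigr|\le2v_{\mathfrak p}(\mathfrak D(f)).$$

*Proof.* Put $\mathcal I=\Psi\mathrm{IC}_{Y_\eta}$, and let $\mathcal A\subset\mathcal I$ be the image of $\Lambda_{Y_s}[n-1]$. Then $\mathcal I/\mathcal A$ is a quotient of $\Phi_f$. The map onto $\mathcal A$ is generically an isomorphism. So $\mathcal A$ surjects onto $\mathrm{IC}_{Y_s}$, with kernel $\mathcal A_0$ supported in dimension at most $n-2$.

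Self-duality gives a surjection $\mathcal I\to\mathbb D\mathcal A_0$. It kills $\mathcal A$, because $\mathrm H^{1-n}(Y_s;\mathbb D\mathcal A_0)=0$. Thus both $\mathcal I/\mathcal A$ and $\mathbb D\mathcal A_0$ are quotients of $\Phi_f$. Apply Lemmas 3.3.2 and 4.2. ∎

## 6. Betti number estimates

We now allow a singular ambient variety, and then several equations. If $Z$ is closed in $Y$, excision shows that each of $B_{\mathfrak p}(Y)$, $B_{\mathfrak p}(Z)$ and $B_{\mathfrak p}(Y\setminus Z)$ is at most the sum of the other two. We write $X_f$ for the zero locus of $f$ on $X$.

**Theorem 6.1.** *Let $X\subset\mathbb P^N_{\mathcal O_K}$ be closed, with $\dim X_K=n\ge1$. For forms $f$ of degree $d$,*
$$\widehat B(X_f)\le\bigl((n+1)\deg(X_K)d^n+O(d^{n-1})\bigr)h(f)+O_d(1).$$
*The implied constants depend on $X$ but not on $f$.*

*Proof.* A fixed prime contributes $O_d(1)$, since the Betti numbers of both fibres are bounded independently of $f$ and $\ell$ ([PZZ, Theorems 1 and 4], or [Org]). We may therefore omit any finite set of primes that does not depend on $f$.

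With such omissions allowed, we prove the bound for every closed $X\subset\mathbb P^N\times\mathbb P^{N'}$. Here $f$ is a form on the first factor, possibly zero. The degree is replaced by $L^n\cdot (X_K)_{\mathrm{red}}$, where $L$ and $A$ are the two hyperplane classes. We use induction on $n$.

For $n=0$ we only need the bound $O(1)h(f)+O_d(1)$. Fix integral coordinates for the points $x\in X(\bar K)$ in a finite Galois extension of $K$. Outside a finite set of primes, $B_{\mathfrak p}(X_f)$ counts the $x$ for which $f(x)$ is nonzero but reduces to zero. This count is at most the valuation of the product of the nonzero values $f(x)$. The product formula gives the bound.

Let $n\ge1$. Resolve the $n$-dimensional components of $(X_K)_{\mathrm{red}}$, and spread out the resolution. It differs from $X_{\mathrm{red}}$ along subschemes of smaller dimension. By excision and induction, these contribute $O(d^{n-1})h(f)+O_d(1)$. So we may assume that $X$ is smooth of pure relative dimension $n$.

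Put $d'=\lceil d/4\rceil$. Fix a form $b$ of bidegree $(4d'-d,4)$ that vanishes on no component of $X_K$; four forms suffice for all $d$. Since $X_f\setminus X_b=X_{fb}\setminus X_b$,
$$B_{\mathfrak p}(X_f)\le B_{\mathfrak p}(X_{fb})+B_{\mathfrak p}(X_b)+B_{\mathfrak p}((X_b)_f).$$
Induction handles the last two terms.

In the Segre–Veronese embedding of bidegree $(d',1)$, the form $fb$ is the restriction of a quartic with the same coefficients. The quartics with a singular zero on $X_{\bar K}$ form a hypersurface. Its degree is the $n$-th Chern number of the bundle of first jets of $\Theta=4d'L+4A$ [GKZ, Ch. 2], namely
$$\sum_{i=0}^n(i+1)\,c_{n-i}(\Omega^1_{X_K})\,\Theta^i=(n+1)(L^n\cdot X_K)\,d^n+O(d^{n-1}).$$
Choose an equation $\Delta$ of this hypersurface over $\mathcal O_K$. A nonzero coefficient $c$ of $\Delta_{fb}$ has height at most $\deg\Delta\cdot h(f)+O_d(1)$. Lemmas 3.3.2 and 4.2 give $B_{\mathfrak p}(X_{fb})\le v_{\mathfrak p}(c)$, which completes the induction. ∎

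For systems of equations we also consider
$$B'_{\mathfrak p}(Y)=\sup_{\ell\ne p}\sum_i\bigl|\dim \mathrm H^i(Y_s;\Lambda)-\dim \mathrm H^i(Y_\eta;\Lambda)\bigr|.$$

**Lemma 6.2.** *Let $F_0,\dots,F_r$ be nonzero forms on $\mathbb P^n_{\mathcal O}$ whose product $F$ has degree at least $4$. Let $j\colon U=\{F_0\ne0\}\to\mathbb P^n$ be the inclusion, and put $Y=U\cap\{F_1=\dots=F_r=0\}$.*

1. *Both $B_{\mathfrak p}(Y)$ and $B'_{\mathfrak p}(Y)$ are at most $2^r\,v(\operatorname{disc}_F)$.*
2. *If $v(\operatorname{disc}_F)=0$, then $j_!\Lambda_Y$ and $j_!\mathbb D\Lambda_Y$ are ULA, where $\Lambda_Y$ is regarded as a sheaf on $U$.*

*Proof.* For $I\subset\{1,\dots,r\}$, let $U_I\subset U$ be the locus $\prod_{i\in I}F_i\ne0$, and put $\mathcal F_I=\Lambda_{U_I}[n]$. The Koszul resolution builds $\Lambda_Y$ from shifts of the $2^r$ complexes $\mathcal F_I$, each occurring once.

Let $U'=\{F\ne0\}$. There is a distinguished triangle on $\mathbb P^n_{\mathcal O}$,
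$$\Lambda_{U_I\setminus U'}[n-1]\to\Lambda_{U'}[n]\to j_!\mathcal F_I.$$
All three terms become perverse after a shift by $1$, since $U_I\setminus U'$ is a Cartier divisor in $U_I$. By 3.2.1(2), $\Phi(j_!\mathcal F_I)$ is a quotient of $\Phi_F$. Hence
$$\|\Phi(j_!\mathcal F_I)\|_{\deg F}\le v(\operatorname{disc}_F).\tag{6.1}$$
Lemma 3.3.2 now gives the bound for $B_{\mathfrak p}(Y)$.

For a complex $\mathcal F$ on $U$, consider
$$j_*\mathcal F_s\xrightarrow{\ \alpha\ }j_*\Psi\mathcal F_\eta\xleftarrow{\ \beta\ }\Psi j_*\mathcal F_\eta .$$
When $\mathcal F=\Lambda_Y$, the outer terms compute the ordinary cohomology of the two fibres. When $\mathcal F=\mathcal F_I$, the cone of $\alpha$ is the perverse sheaf $j_*\Phi(\mathcal F_I)$, and $\beta$ is surjective. By 3.1.2 and Lemma 3.2.2,
$$[\operatorname{Cone}\alpha]+[\ker\beta]=[\Phi(j_!\mathcal F_I)].$$
So the cohomology of the two cones has total dimension at most $v(\operatorname{disc}_F)$. Summing over $I$ bounds $B'_{\mathfrak p}(Y)$.

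Suppose that $v(\operatorname{disc}_F)=0$. By (6.1) and Lemma 3.3.2(3), each $j_!\mathcal F_I$ is ULA and the corresponding $\beta$ is an isomorphism. Then $\mathbb D\mathcal F_I$ is ULA. The complex $\Phi(j_!\mathbb D\mathcal F_I)$ is thus the cone of the dual of $\beta$, and it vanishes. The Koszul resolution gives (2). ∎

In what follows, $C(n)$ denotes an effectively computable constant that depends only on $n$ and may change between statements.

**Lemma 6.3.** *Let $Z\subset\mathbb P^n_{\mathcal O_K}$ be defined by forms $f_1,\dots,f_r$ of degree $d\ge2$ and joint height $h$. Let $j\colon U\to\mathbb P^n$ be the complement of a coordinate hyperplane $x=0$, and put $Y=Z\cap U$. There is a nonzero $c\in\mathcal O_K$ such that:*

1. $h(c)\le C(n)d^n(h+\log d)$;
2. $B_{\mathfrak p}(Y)$ *and* $B'_{\mathfrak p}(Y)$ *are at most* $2^{n+1}v_{\mathfrak p}(c)$ *for every* $\mathfrak p$;
3. $j_!\Lambda_Y$ *and* $j_!\mathbb D\Lambda_Y$ *are ULA over* $\mathcal O_K[1/\ell c]$ *for every* $\ell$.

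*Proof.* If all $f_i$ are zero, take $c=1$. Otherwise introduce indeterminates $u_{ki}$ and put
$$F_k=\sum_iu_{ki}f_i\quad(1\le k\le n+1),\qquad F=xF_1\cdots F_{n+1}.$$
The discriminant for forms of degree $\deg F$ has degree $D'=(n+1)^{n+1}d^n$. Let $c$ be a nonzero coefficient of $\operatorname{disc}_F\in\mathcal O_K[u,g]$.

The monomial belonging to $c$ involves at most $(n+1)D'$ of the variables $u_{ki}$. Set the others equal to zero. When the remaining ones have absolute value $1$,
$$\|\sigma F\|_1\le\bigl((n+1)D'(2d)^nH_\sigma\bigr)^{n+1}.$$
Cauchy's inequality and (5.1) give (1).

Fix $\mathfrak p$. Over either geometric fibre, $n+1$ general linear combinations of the $f_i$ cut out $Z$ as a set. Specialize $u$ to integers of a finite unramified extension of $K_{\mathfrak p}$ so that:

- the $F_k$ are nonzero and cut out $Z$ set-theoretically in both fibres;
- the valuation of the polynomial $\operatorname{disc}_F$ does not increase.

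This is possible because the conditions hold on dense open subsets of the two fibres of the parameter space, and every residue class is Zariski dense in the generic fibre. The specialized form has $v(\operatorname{disc}_F)\le v_{\mathfrak p}(c)$. Lemma 6.2 now gives (2) and (3). ∎

**Theorem 6.4.** *Let $Y\subset\mathbb A^n_{\mathcal O_K}$ be defined by polynomials of degree at most $d$, where $d\ge2$, and of joint height $h$. Then*
$$\sum_{\mathfrak p}\bigl(B_{\mathfrak p}(Y)+B'_{\mathfrak p}(Y)\bigr)\lambda(\mathfrak p)\le C(n)d^n(h+\log d).$$

*Proof.* Homogenize the equations to degree $d$. Apply Lemma 6.3 to the hyperplane at infinity, and use the product formula. ∎

## 7. Uniformity in $p$ and $\ell$

Any polynomial map becomes a coordinate projection after passing to its graph, so the next theorem applies to all such maps.

**Theorem 7.1.** *Let $Y$ be as in Theorem 6.4, and let $\pi\colon Y\to\mathbb A^m$ be a coordinate projection. There is a nonzero $c\in\mathcal O_K$ with $h(c)\le C(n)d^n(h+\log d)$ such that the following holds for every $\ell$. Over $S=\operatorname{Spec}\mathcal O_K[1/\ell c]$, the complexes $\pi_!\Lambda$ and $\pi_*\Lambda$ are ULA, and their formation commutes with every base change $S'\to S$.*

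*Proof.* Let $j\colon\mathbb A^n\to\mathbb P^{n-m}\times\mathbb A^m$ be the inclusion, and cover the target by its $n-m+1$ standard affine charts. In each chart, $j$ is the identity or the complement of a coordinate hyperplane. There $Y$ is defined by polynomials of degree at most $2d$ with the original coefficients.

Embed each chart in $\mathbb P^n$, apply Lemma 6.3, and let $c$ be the product of the resulting elements. Then $j_!\Lambda_Y$ and $j_!\mathbb D\Lambda_Y$ are ULA over $S$. By 3.2.1(4), the complex $j_*\Lambda_Y=\mathbb Dj_!\mathbb D\Lambda_Y$ is ULA and its formation commutes with base change. Proper direct image to $\mathbb A^m$ preserves these properties. ∎

Take $m=0$ and fix an embedding $K\subset\mathbb C$. Dévissage and Artin's comparison theorem give
$$\mathrm H^i(Y_{\bar{\mathfrak p}};\mathbb Z_\ell)\simeq \mathrm H^i(Y(\mathbb C);\mathbb Z)\otimes\mathbb Z_\ell\qquad(\mathfrak p\nmid c,\ \ell\ne p),$$
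and likewise with compact supports. At these primes the $\ell$-adic Betti numbers are independent of $\ell$. At the remaining primes, Theorem 6.4 bounds the total possible discrepancy of the Betti numbers with coefficients in $\mathbb F_\ell$.

Inertia acts trivially on the image of specialization. So for a hypersurface, Theorem 5.2 also shows that the tame conductor exponents of all the groups $\mathrm H^i(Y_{\bar K};\mathbb F_\ell)$ at $\mathfrak p\nmid\ell$ add up to at most $v_{\mathfrak p}(\mathfrak D(f))$. The wild part is not treated here.

**Problem 7.2.** *For a hypersurface with singular generic fibre, does Theorem 5.2(1) remain true when the Swan conductors of the groups $\mathrm H^i(Y_{\bar K};\mathbb F_\ell)$ are added to the left side?*

The proof of Lemma 4.2 uses only the discs $\Omega_a$ with $a<1$. The smaller discs also contribute to $v(\Delta_f)$, and they are the natural place to look for these conductors.
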